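\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\D}{\Delta}
\newcommand{\m}{\mathsf m}
\newcommand{\cD}{\mathcal D}
\newcommand{\ov}{\overline}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\mult}{\operatorname{mult}}

\begin{document}

\title{The depth of a highly supertransitive subfactor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{46L37}
\keywords{subfactors, principal graphs, supertransitivity}

\begin{abstract}
Suppose that the principal graph of a subfactor of index $\delta^2>4$ first branches after a chain of $n-1$ edges. We show that if $n$ exceeds an absolute constant, then the whole graph has depth $O(n\ell)$ and the global index is $\delta^{O(n\ell)}$, where $\ell=1+\log\log\delta^2/\log n$. It follows that only finitely many such standard invariants lie below any given index. If the even part is of Frobenius type, we deduce that $n=O(h^2+h\log\log\delta^2)$, where $h$ is the degree of the index.
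\end{abstract}
\maketitle

\section{Introduction}

Let $N\subset M$ be an irreducible subfactor of index $\delta^2>4$, and write $\delta=q+q^{-1}$ with $q>1$. Its planar algebra $P$ contains the Temperley--Lieb planar algebra $TL$. If $P=TL$, the principal graph $\Gamma$ is $A_\infty$. Otherwise we let $n$ be the least integer with $P_n\neq TL_n$. Then $\Gamma$ begins with a chain of $n-1$ edges, and $n-1$ is called the {\it supertransitivity}.

Haagerup's list of candidate graphs \cite{H} contains a series $\Gamma_k$ with $n=4k+4$ and depth $n+2$. It is realized for $k=0,1$ (\cite{AH}, \cite{BMPS}) and for no other $k$ (\cite{AY}). Asaeda and Haagerup \cite{AH2} constructed a compatible fusion algebra for every $k$, so the mere existence of fusion rules does not explain why the series stops. Jones asked whether $n$ can be arbitrarily large \cite[Question 3.2.3]{J}. The largest known value is $n=8$.

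Calegari, Morrison and Snyder \cite{CMS} and Calegari and Guo \cite{CG} showed that every series obtained by lengthening arms of a fixed finite graph stops. These results require the rest of the graph to be known. Graphs with an unknown continuation have been treated case by case, up to index $5\frac14$ (\cite{JMS}, \cite{AMP}). Our main theorem bounds the size of an arbitrary continuation, at an arbitrary index. Let $D$ be the global index, namely the sum of the squared dimensions of the even vertices of $\Gamma$.

\begin{theorem}\label{main}
There are absolute constants $n_0$ and $C$ with the following property. Suppose $P\ne TL$ and $n\geq n_0$, and put
$$\ell=1+\frac{\log\log\delta^2}{\log n}.$$
Then
\begin{itemize}
\item[(a)] $\Gamma$ is finite, of depth at most $Cn\ell$,
\item[(b)] $D\leq\delta^{Cn\ell}$,
\item[(c)] every eigenvalue of $\Gamma$ other than $\pm\delta$ has absolute value at most $q^{\alpha}+q^{-\alpha}$, where $\alpha=\frac12+C\frac{\log n}{n}$.
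\end{itemize}
\end{theorem}

Thus the depth is linear in the supertransitivity, as it is for $\Gamma_k$, whenever the logarithm of the index is at most polynomial in $n$. Some threshold $n_0$ is needed. The subfactors coming from $S_{k-1}\subset S_k$ have $n=4$ and depth linear in the index, and the vector representation of $SU(3)$ gives $n=3$ with infinite depth. We give two applications.

\begin{theorem}\label{finite}
For every $I_0$, only finitely many standard invariants other than $TL$ have $n\geq n_0$ and index in $(4,I_0]$.
\end{theorem}

A fusion category is of {\it Frobenius type} if the dimension of each simple object divides the global dimension in the ring of algebraic integers. This is the categorical form of the property predicted by Kaplansky's sixth conjecture. In the next theorem it is a hypothesis.

\begin{theorem}\label{frob}
Suppose that $N\subset M$ has finite depth and that its category of $N$-$N$ bimodules is of Frobenius type. Let $h=[\Q(\delta^2):\Q]$. Then
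$$n\leq C(h^2+h\log\log\delta^2)$$
for an absolute constant $C$.
\end{theorem}

We do not settle Jones's question. We do not exclude a sequence of finite depth subfactors for which both $n$ and the index tend to infinity. We have not computed $n_0$, and our proof gives a value far above $8$.

The proof of Theorem \ref{main} was suggested by Terwilliger's diameter bound for graphs with many shortest cycles (\cite{T}; see \cite{KC} for recent work). There, the edges which lead from a vertex towards the root are transported around a cycle to a more distant vertex. We replace the cycle by a quadratic tangle \cite{J}. We replace the counting of edges by the entropy of a random walk, in the sense of \cite{KV} and \cite{HI}. The norm computations of Section \ref{ladder} are modelled on those for random tensor networks \cite{HNQ}.

In Section \ref{loops} we attach measures on loops of $\Gamma$ to elements of $P$, and prove Theorem \ref{main}(c). In Section \ref{depth} we prove parts (a) and (b). Theorems \ref{finite} and \ref{frob} are proved in Section \ref{arith}.

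\section{Loops on the principal graph and the spectral gap}\label{loops}

\subsection{Notation}
From now on $P\neq TL$. Then $\delta^2\geq(5+\sqrt{13})/2$ by \cite{H}, \cite{JMS}, so $q>1.3$. The symbols $\lesssim$, $O(\cdot)$ and $C$ refer to absolute constants, and $n$ is assumed to be larger than an absolute constant whenever needed. The quantum integers satisfy
$$q^k\leq[k+1]\lesssim q^k,\qquad [k+1]=q^k(1+O(q^{-2})).$$

Let $X_k$ be the alternating tensor product of $k$ generating bimodules, with the shading determined by the context. Thus $\End(X_k)=P_{k,\pm}$, and this equals $TL_k$ for $k<n$ in both shadings. We write $\tr$ for the unnormalized trace and $\|x\|^2=\tr(x^*x)$. By sphericality, $\|x\|$ does not depend on how the boundary of $x$ is divided into source and target. The Jones--Wenzl projection $f_k\in\End(X_k)$ has trace $[k+1]$.

Let $V$ be the vertex set of $\Gamma$, $*$ its root, $\D$ its adjacency matrix and $d(v)\geq1$ the dimension of $v$. Put $\pi(v)=d(v)^2$. The even and the odd vertices each have total mass $D$, which may be infinite. Define polynomials by $R_0=1$, $R_1(\lambda)=\lambda$ and $R_{k+1}=\lambda R_k-R_{k-1}$. Then $R_k(\D)_{vw}=\dim\Hom(w,v\otimes f_k)$, and
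$$A_k(v,w)=\frac{R_k(\D)_{vw}\,d(w)}{[k+1]\,d(v)}$$
defines commuting self-adjoint Markov operators on $L^2(V,\pi)$. If $A_k(v,w)\neq0$, then
\begin{equation}\label{harnack}
d(w)/d(v)\geq[k+1]^{-1},\qquad A_k(v,w)\geq[k+1]^{-2}.
\end{equation}
The Temperley--Lieb fusion rules give
\begin{equation}\label{product}
A_kA_l=\sum_{i=0}^{\min(k,l)}c_iA_{k+l-2i},\qquad c_i=\frac{[k+l-2i+1]}{[k+1][l+1]}\lesssim q^{-2i}.
\end{equation}

\subsection{Measures on loops}
Put $H_k(v,w)=\Hom(w,v\otimes X_k)$. It has an orthonormal basis indexed by the paths of length $k$ from $v$ to $w$. We use the embedding of $P$ in the graph planar algebra of $\Gamma$ (\cite{JP}; for infinite $\Gamma$ see \cite[Section 6.2]{QC}) in the following form.
\begin{itemize}
\item A morphism $x\colon X_k\to X_l$ acts by operators $x_{vw}\colon H_k(v,w)\to H_l(v,w)$, compatibly with the planar operations and the adjoint. For a family $Y$ of operators $Y_{vw}$ on $H_k(v,w)$, put
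$$\Tr_v(Y)=\sum_w\frac{d(w)}{d(v)}\operatorname{trace}(Y_{vw}).$$
Then $\Tr_v(x)=\tr(x)$ for $x\in\End(X_k)$.
\item A {\it loop around $x$} labels the boundary regions of $x$ by vertices and the boundary points by edges. Cutting it at two regions, labelled $v$ and $w$, gives two paths $\gamma,\gamma'$ from $v$ to $w$. The number
\begin{equation}\label{amp}
\sqrt{d(v)d(w)}\,\langle x_{vw}\gamma,\gamma'\rangle
\end{equation}
does not depend on the cut.
\end{itemize}
Let $\m_x$ be the measure on loops given by the squared modulus of \eqref{amp}. For a self-adjoint $K\in\End(X_k)$, let $\m^K$ be the signed measure on paths given by $\m^K(\gamma)=d(v)d(w)\langle K_{vw}\gamma,\gamma\rangle$. Taking a partial trace of $K$ corresponds to taking a marginal of $\m^K$. If $K=f_{k_1}\otimes\cdots\otimes f_{k_l}$, then under $\m^K/\tr(K)$ the vertices at the ends of the blocks form a Markov chain, started from $\pi$, with transitions $A_{k_1},\dots,A_{k_l}$.

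An {\it arc} is a set $I$ of consecutive boundary points of $x$. Regard $x$ as a morphism $x_I$ with source $I$, and put
$$K_I=x_I^*x_I,\qquad\kappa_x(I)=\tr(K_I^2).$$
The marginal of $\m_x$ on $I$ is $\m^{K_I}$. Complementary arcs have the same $\kappa_x$. Deleting an end point of $I$ replaces $K_I$ by a partial trace, and multiplies $\kappa_x(I)$ by at most $\delta$. If $\|x\|=1$, $|I|=k<n$, and $x$ is killed by the caps inside $I$, then $K_I$ lies in $TL_k$ and is killed by caps. Hence
\begin{equation}\label{window}
K_I=f_k/[k+1].
\end{equation}

Fix a unit vector $S\in P_n$ orthogonal to $TL_n$. Any capping of $S$ lies in $TL_{n-1}$ and is orthogonal to it, so it vanishes. The same holds for the rotations of $S$, which provide both shadings. By \eqref{window} and the remarks before it, an arc of $k$ points satisfies
\begin{equation}\label{purS}
\kappa_S\lesssim q^{-n+|k-n|}\quad(k\neq n),\qquad\kappa_S\lesssim q^{-n+2}\quad(k=n).
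\end{equation}

\subsection{Reading a morphism sideways}
Let $I,J$ be adjacent arcs with $|I|=t$ and $|J|=s$. Let $K$ be a self-adjoint endomorphism of the strands of $I\cup J$ which is unchanged when multiplied by $f_t$ on $I$. Reading $K$ sideways gives a morphism $\widehat K$ from the two copies of $I$ to the two copies of $J$. The two copies of $I$ meet at the end of $I$ away from $J$. Let $K^{(k)}$ be the partial trace of $K$ over the $t-k$ points of $I$ farthest from $J$.

For $0\leq k\leq t$, let $V_k\colon f_{2k}\to f_t\otimes f_t$ be the morphism which inserts $t-k$ nested cups in the middle. The theta formula \cite{KL} gives
$$\|V_k\|^2=\frac{[t+k+1]!\,[t-k]!\,([k]!)^2}{([t]!)^2\,[2k]!}.$$
This is comparable to $q^{t+k}$, because $\prod_{i\ge1}(1-q^{-2i})\gtrsim1$. The projection of $f_t\otimes f_t$ onto its summand $f_{2k}$ is $\Pi_k=[2k+1]\,\|V_k\|^{-2}\,V_kV_k^*$.

\begin{lemma}\label{fold}
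If $2t<n$, then $\widehat K^*\widehat K=\sum_{k=0}^t\lambda_k\Pi_k$ with $0\leq\lambda_k\lesssim q^{-t-k}\|K^{(k)}\|^2$.
\end{lemma}
\noindent{\bf Proof.}
The element $\widehat K^*\widehat K$ lies in $P_{2t}=TL_{2t}$ and is supported under $f_t\otimes f_t$. So it is a combination of the $\Pi_k$, and $\lambda_k=\|\widehat KV_k\|^2/\|V_k\|^2$. Finally, $\widehat KV_k$ is $K^{(k)}$ read sideways and composed with $f_{2k}$. \qed
\medskip

Fix the label $z$ of the region between $I$ and $J$. By Frobenius reciprocity, an operator $Y$ on the paths of length $t$ starting at $z$ corresponds to a vector $\widehat Y\in H_{2t}(z,z)$, with $\|\widehat Y\|^2=\Tr_z(Y^*Y)$. Let $F$ and $G$ be real functions of the paths from $z$ along $I$ and along $J$ respectively, regarded as diagonal operators. By \eqref{amp},
\begin{equation}\label{pairing}
\int_zFG\,d\m^K=\langle\widehat K\widehat F,\widehat G\rangle,
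\end{equation}
where $\int_z$ is the integral over the paths having the label $z$ there, divided by $\pi(z)$. On the right we may replace $F$ by $f_tFf_t$. We may likewise compress $G$ by any projection on $J$ which leaves $K$ unchanged.

\subsection{The spectral gap}
\begin{proposition}\label{gap}
If $\tilde q+\tilde q^{-1}$ lies in the spectrum of $\D$ and $1\leq\tilde q<q$, then $\tilde q^{\,n-1}\lesssim n^2q^{n/2+2}$.
\end{proposition}
\noindent{\bf Proof.}
In this proof we put $t=\lfloor(n-1)/2\rfloor$ and $s=n+1-t$. Take adjacent arcs $I,J$ of $S$ of these lengths, and put
$$Z=K_{I\cup J}-f_{n+1}/[n+2].$$
By \eqref{window}, $Z^{(k)}=0$ for $k\leq t-2$. By \eqref{purS}, $\|Z^{(k)}\|^2\lesssim q^{2-n}$ for $k=t-1,t$. So by Lemma \ref{fold}, the square of the operator norm of $\widehat Z$ is $\lesssim q^{3-2t-n}$.

Let $w$ and $y$ be the labels at the outer ends of $I$ and $J$. For a real $\xi\in L^2(V,\pi)$, put $F=\xi(w)-\xi(z)$ and $G=\xi(y)-\xi(z)$. Apply \eqref{pairing} to $Z$, compressing by $f_t$ and $f_s$. Then sum over $z$ with weights $\pi(z)$, using both shadings of $S$. The Cauchy--Schwarz inequality gives
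$$\Big|\int FG\,d\m^Z\Big|\lesssim q^{2-t}\,\langle\xi,(1-A_t)\xi\rangle^{1/2}\,\langle\xi,(1-A_s)\xi\rangle^{1/2}.$$
The marginals of $\m^Z$ on $I$ and on $J$ vanish, so only the term $\xi(w)\xi(y)$ contributes on the left. Under $\m_S$, the pair $(w,y)$ is also the pair of ends of the complementary arc, which has length $n-1$. Hence the integral equals $\langle\xi,(A_{n-1}-A_{n+1})\xi\rangle$. Moreover $1-A_l\leq l^2(1-A_1)$, by the triangle inequality along a path distributed according to $f_l/[l+1]$. Therefore
\begin{equation}\label{opineq}
A_{n-1}-A_{n+1}\leq Cn^2q^{2-t}(1-A_1).
\end{equation}

Put $\lambda=\tilde q+\tilde q^{-1}$ and $\rho_l=R_l(\lambda)/[l+1]$. The ratios $r_l=R_{l+1}/R_l$ satisfy $r_l(\lambda)=\lambda-1/r_{l-1}(\lambda)$. By induction, $r_l(\delta)-r_l(\lambda)\geq\delta-\lambda$. Since $r_l(\delta)\leq\delta$, we get $\rho_{l+1}\leq(\lambda/\delta)\rho_l$, and so $\rho_{n-1}-\rho_{n+1}\geq(1-\lambda/\delta)\rho_{n-1}$. Now \eqref{opineq} gives $\rho_{n-1}\lesssim n^2q^{2-t}$. The result follows, as $R_{n-1}(\lambda)\geq\tilde q^{\,n-1}$ and $t\geq n/2-1$. \qed
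\medskip

The spectrum of $\D$ is symmetric, so this proves Theorem \ref{main}(c). In particular, apart from $\pm\delta$, the spectrum lies in $[-\lambda_*,\lambda_*]$, where $\lambda_*=q^{2/3}+q^{-2/3}$.

\begin{cor}\label{mixing}
Let $\xi,\eta$ be finitely supported real functions, each supported on vertices of one parity, and let these parities differ by $k$ modulo $2$. With the convention $1/\infty=0$,
$$\Big|\langle\xi,A_k\eta\rangle-\frac{\pi(\xi)\pi(\eta)}{D}\Big|\leq(k+1)q^{-k/3}\|\xi\|_2\|\eta\|_2.$$
\end{cor}
\noindent{\bf Proof.}
On $[-\lambda_*,\lambda_*]$ we have $|R_k|\leq(k+1)q^{2k/3}$. An $L^2$ eigenfunction of $A_1$ with eigenvalue $\pm1$ is constant on each parity class, and such functions exist exactly when $D<\infty$. \qed

\subsection{Two copies of $S$}\label{ladder}
The bound \eqref{purS} loses a factor $q^2$ for the arcs of length $n$. This loss can be real when $S$ is close to a multiple of a small projection. We remove it by using two copies of $S$. For the rest of Sections \ref{loops} and \ref{depth}, put
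$$t=\lfloor(n-1)/8\rfloor,\qquad a=n-2t,\qquad m=2a,\qquad r=\lfloor\sqrt n\rfloor.$$
Join two copies of $S$ along $4t$ consecutive strands, rotating one of them if the shading requires it. By \eqref{window} the result has squared norm $1/[4t+1]$. Let $x$ be its normalization; it is available in either shading.

The boundary of $x$ consists of two groups of $2a$ points, one from each copy, and $x$ is killed by the caps inside either group. Let $B$ and $T$ be the regions in the middle of the first and the second group. They divide the boundary into a {\it first side} and a {\it second side}. Read from $B$ to $T$, each side has $a$ points of the first group followed by $a$ points of the second.

\begin{lemma}\label{flat}
Let $W$ be an arc containing exactly one of the two junctions of the groups, with $a+i$ points in the first group and $a+j$ points in the second. If $|i|,|j|,|i-j|\leq2t$, then $\kappa_x(W)\lesssim q^{-m+|i+j|}$.
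\end{lemma}
\noindent{\bf Proof.}
For each copy of $S$, let $I$ be the $4t$ joined strands and let $J$ be its part of $W$. This gives two endomorphisms $K,K'$, and Lemma \ref{fold} applies to both since $8t<n$. Read sideways, $K_W$ is $[4t+1]$ times the composite of $\widehat K$ with $\widehat K'$ turned through $180^\circ$. The projections $\Pi_k$ are invariant under this rotation. Therefore
$$\kappa_x(W)=[4t+1]^2\sum_{k=0}^{4t}\lambda_k\lambda'_k\,[2k+1]\lesssim\sum_{k=0}^{4t}\|K^{(k)}\|^2\,\|K'^{(k)}\|^2.$$
The two factors on the right are values of $\kappa_S$ on arcs of lengths $n+e+i$ and $n+e+j$, where $e=k-2t$. We have $|e+i|+|e+j|=\max(|2e+i+j|,|i-j|)$, and this equals $|i-j|$ if $e+i$ or $e+j$ vanishes. So \eqref{purS} gives
$$\kappa_x(W)\lesssim q^{-2n}\big(q^{4t+|i+j|}+(4t+1)q^{2t+4}\big)\lesssim q^{-2n+4t+|i+j|}.$$
Since $m=2n-4t$, this is the claim. \qed
\medskip

Let $z$ be the region on the first side at $t$ steps from $B$. Let $y$ be the region on the second side at $r$ steps from $T$. We use the letters $B,z,T,y$ also for the labels of these regions.

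\begin{lemma}\label{extract}
Let $\psi\geq0$ be a function on $V$. Let $E\subset V\times V$ satisfy $A_r(T,\{y:(y,T)\in E\})\leq\varepsilon$ for every $T$. Then for every vertex $z$,
$$\int_z\psi(B)1_E(y,T)\,d\m_x\lesssim\Big(t\,(A_t\psi)(z)^2+q^{2r-2t}A_t(\psi^2)(z)\Big)^{1/2}\varepsilon^{1/2}.$$
\end{lemma}
\noindent{\bf Proof.}
Let $I$ be the arc from $z$ back to $B$, and let $J$ be the arc from $z$ through $T$ to $y$. Put $j=t-r$, $s=|J|=m-j$ and $K=K_{I\cup J}$. Lemma \ref{flat} gives $\|K^{(k)}\|^2\lesssim q^{-m+|k-j|}$. By Lemma \ref{fold},
$$\lambda_k\lesssim q^{-t-s-2\min(k,j)}.$$

Put $F=\psi(B)f_t$. Then $\|\widehat F\|^2=[t+1]A_t(\psi^2)(z)$. Let $F_k\geq0$ be the partial trace of $F$ down to $k$ strands, so that $\Tr_z(F_k)=[t+1](A_t\psi)(z)$. Since $F_k$ is supported under $f_k$, \eqref{harnack} gives $\Tr_z(F_k^2)\leq[k+1]\Tr_z(F_k)^2$. Hence
$$\|\Pi_k\widehat F\|^2\lesssim q^{k-t}\,\Tr_z(F_k^2)\lesssim q^{t+2k}(A_t\psi)(z)^2.$$
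Using this for $k<j$, and the value of $\|\widehat F\|$ for $k\geq j$, we obtain
$$\|\widehat K\widehat F\|^2\lesssim q^{-s}\Big(t\,(A_t\psi)(z)^2+q^{-2j}A_t(\psi^2)(z)\Big).$$
The projection $Q=f_{a-t}\otimes f_a\otimes f_r$ on $J$ leaves $K$ unchanged. The vector corresponding to $Q1_EQ$ has squared norm at most $\Tr_z(Q1_E)\lesssim q^s\varepsilon$. Now apply \eqref{pairing}. \qed

\section{The bound on the depth}\label{depth}

\subsection{Entropy}
A {\it density} is a finitely supported function $u\geq0$ on vertices of one parity, with $\pi(u)=1$. Its entropy is $H(u)=-\pi(u\log u)$. This is non-negative, and at most the logarithm of the $\pi$-mass of the support. Put
$$u_k=A_k1_{\{*\}},\qquad\Phi(k)=2k\log q-H(u_k).$$
Then $\Phi(k)\leq2k\log q$. For $k<n$ we have $H(u_k)=2\log[k+1]$, so $\Phi(k)\leq0$.

For a density $u$, let $\PP_u$ be the law of a pair $(v,w)$ in which $v$ has law $u\pi$ and $w$ has law $A_k(v,\cdot)$. Put
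$$\chi_k(v,w)=\log\frac{[k+1]^2(A_ku)(w)}{u(v)}.$$
By \eqref{harnack}, $\chi_k\geq0$. Its mean is
$$\cD_k(u):=\EE_u\chi_k=2\log[k+1]+H(u)-H(A_ku).$$
Since $\EE_u[(A_ku)(w)/u(v)]\leq1$, we also have
\begin{equation}\label{tail}
\PP_u(\chi_k\geq2\log[k+1]+L)\leq e^{-L}.
\end{equation}

\begin{lemma}\label{entropy}
Let $u=A_{l_1}\cdots A_{l_i}1_{\{*\}}$ with $i\leq3$, and put $l=l_1+\dots+l_i$. Then
$$\cD_k(u)=\Phi(l+k)-\Phi(l)+O(1).$$
In particular $\Phi(l+k)\geq\Phi(l)-C$ and $\Phi\geq-C$. Moreover, for $l\geq1$,
$$\cD_1(u_l)=\Phi(l+1)-\Phi(l)+O(q^{-2}\log q).$$
\end{lemma}
\noindent{\bf Proof.}
The paths from $*$, distributed according to $f_{l+1}/[l+2]$, give a random pair $(v,w)$ of adjacent vertices with laws $u_l\pi$ and $u_{l+1}\pi$. By \eqref{harnack}, $u_l(v)\leq\delta^2(A_1u_l)(w)$. Gibbs' inequality then gives $H(u_l)\geq H(u_{l+1})-2\log\delta$. The same argument works with $l$ and $l+1$ interchanged, so $|H(u_{l+1})-H(u_l)|\leq2\log\delta$.

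By \eqref{product}, $u$ and $A_ku$ are convex combinations of the densities $u_{l-2j}$ and $u_{l+k-2j}$ respectively, with coefficients $c_j\lesssim(j+1)^2q^{-2j}$. The entropy of a convex combination differs from the average of the entropies by at most $-\sum c_j\log c_j$. Hence $H(u)=H(u_l)+O(1)$ and $H(A_ku)=H(u_{l+k})+O(1)$. For the last statement, argue in the same way with $A_1u_l=(1-c)u_{l+1}+cu_{l-1}$, where $c\leq q^{-2}$. \qed

\subsection{Transport of entropy}
We show that the increase of $\Phi$ during $t$ steps reappears, about $m$ steps later, during only $r$ steps.

\begin{proposition}\label{transport}
If $D\geq\delta^{3(k+m)}$, then
$$\Phi(k+t)-\Phi(k)\leq C\big(\Phi(k+m)-\Phi(k+m-r)\big)+C.$$
\end{proposition}
\noindent{\bf Proof.}
Put $u=u_k$ and $u'=A_{a-r}A_au$. By Lemma \ref{entropy} it suffices to show that $\cD_t(u)\lesssim\cD_r(u')+1$. Put $L_1=\frac53r\log q$. We first prove that, for a sufficiently large absolute constant $L_0$,
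\begin{equation}\label{tails}
\PP_u(\chi_t\geq4L)\lesssim\PP_{u'}(\chi_r\geq L)+e^{-2L}\qquad(L_0\leq L\leq L_1).
\end{equation}

Choose the shading of $x$ so that $B$ has the parity of $k$. Let $\PP$ be the probability measure $u(B)\,\m_x$ on loops. By \eqref{window}, the pair $(B,z)$ has law $\PP_u$. Let $b(z)$ be the conditional probability, given $z$, that $\chi_t(B,z)\geq4L$. Define the events
\begin{align*}
F&=\{\chi_t(B,z)\geq4L\ \text{ and }\ b(z)\geq e^{-2L}\},\\
E&=\{u'(y)>[r+1]^2e^{-L}(A_ru')(T)\},
\end{align*}
and let $G$ be the complement of $E$. Then
$$\PP(F)\geq\PP_u(\chi_t\geq4L)-e^{-2L},\qquad\PP_{u'}(G)=\PP_{u'}(\chi_r\geq L).$$

\smallskip\noindent{\it Step 1: $\PP(F\cap E)\leq\frac14\PP(F)$.}
Fix $z$ with $b(z)\geq e^{-2L}$, and put $\psi(B)=1_F(B,z)\,u(B)/(A_tu)(z)$. Then $(A_t\psi)(z)=b(z)$ and $\psi\leq[t+1]^2e^{-4L}$. So
$$A_t(\psi^2)(z)\lesssim q^{2t}e^{-4L}b(z)\leq q^{2t}e^{-2L}b(z)^2.$$
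By Markov's inequality, $E$ satisfies the hypothesis of Lemma \ref{extract} with $\varepsilon=e^Lq^{-2r}$. The lemma gives
$$\PP(F\cap E\mid z)\lesssim b(z)\big(tq^{-r/3}+e^{-L}\big)^{1/2}.$$
This is at most $b(z)/4$ when $n$ and $L_0$ are large. Now average over $z$.

\smallskip\noindent{\it Step 2: $\PP(F)\lesssim\PP_{u'}(G)$.}
Regard $x$ as a morphism from the second side to the first. The events $F$ and $G$ are diagonal projections on the first and the second side respectively. For the seminorm $\|Y\|_u^2=\sum_B\pi(B)u(B)\Tr_B(Y^*Y)$, Step 1 says that
$$\|FxG\|_u^2=\PP(F\cap G)\geq\tfrac34\PP(F).$$
Put $K=x^*x$. Then $\tr K=1$, and $\tr K^2\lesssim q^{-m}$ by Lemma \ref{flat}. Let $e\in P_m$ be the spectral projection of $K$ for $[0,\Lambda q^{-m}]$. We choose the absolute constant $\Lambda$ so that $\tr(K(1-e))\leq\frac14$. Applying \eqref{window} to $x(1-e)$ and the arc from $B$ to $z$, we get
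$$\|Fx(1-e)\|_u^2=\tr(K(1-e))\,\PP(F)\leq\tfrac14\PP(F).$$
Hence $\|FxeG\|_u\geq\frac13\PP(F)^{1/2}$. On the other hand $eKe\leq\Lambda q^{-m}Q$, where $Q=f_a\otimes f_{a-r}\otimes f_r$. Under $Q/\tr(Q)$, with $B$ of law $u\pi$, the pair $(y,T)$ has law $\PP_{u'}$. Therefore
$$\|FxeG\|_u^2\leq\|xeG\|_u^2\leq\Lambda q^{-m}\tr(Q)\,\PP_{u'}(G)\lesssim\PP_{u'}(G).$$
This proves \eqref{tails}.

\smallskip\noindent{\it Step 3: integration.}
The supports of $u'$ and $A_ru'$ consist of summands of $X_l$ with $l\leq k+m$, so each has $\pi$-mass at most $\delta^{2(k+m)}$. Markov's inequality and Corollary \ref{mixing} give
\begin{align*}
\PP_{u'}(\chi_r\geq L_1)&\leq[r+1]\,e^{-L_1/2}\,\big\langle\sqrt{u'},A_r\sqrt{A_ru'}\big\rangle\\
&\lesssim q^{r/6}\big(rq^{-r/3}+\delta^{2(k+m)}/D\big)\lesssim rq^{-r/6}.
\end{align*}
So by \eqref{tails}, $\PP_u(\chi_t\geq4L)\lesssim rq^{-r/6}$ for all $L\geq L_1$. Integrate over $L$, using \eqref{tails} on $[L_0,L_1]$ and using \eqref{tail} for $4L\geq2\log[t+1]$. We obtain
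$$\cD_t(u)\lesssim1+\cD_r(u')+t\log q\cdot rq^{-r/6}.$$
The last term is bounded, since $r=\lfloor\sqrt n\rfloor$ and $q>1.3$. \qed

\subsection{The initial estimate}
\begin{proposition}\label{start}
There is an absolute constant $c_0>0$ with $\Phi(4n)\geq c_0n$.
\end{proposition}
\noindent{\bf Proof.}
We distinguish two cases, separated by an absolute constant $\delta_0$ which is chosen in the first.

\smallskip\noindent{\bf Case 1: $\delta\geq\delta_0$.}
We show that $\cD_1(u_k)\gtrsim1$ for $k\geq m$. If $\delta_0$ is large, Lemma \ref{entropy} then gives $\Phi(k+1)-\Phi(k)\gtrsim1$ for these $k$. This suffices, as $m\leq2n$ and $\Phi(m)\geq-C$.

Let $\mathcal N=\End(f_k)\subset\mathcal M=\End(f_k\otimes X_1)$. Let $\tau$ be the normalized trace on $\mathcal M$, with norms $\|\cdot\|_2$ and $\|\cdot\|_4$, and let $\mathcal E\colon\mathcal M\to\mathcal N$ be the conditional expectation.

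We first find a suitable element in the kernel of $\mathcal E$. Regard $x$ as an element of $\End(X_m)$, and put
$$\tilde x=f_{k+1-m}\otimes x,\qquad Q=f_{k+1-m}\otimes f_a\otimes f_{a-1}\otimes1,\qquad Q'=f_k\otimes1.$$
Then $Q\tilde xQ=\tilde x$, $Q'\leq Q$ and $\tr(Q-Q')\lesssim q^{k-1}$. The number $\|\tilde x\|^2$ is comparable to $q^{k+1-m}$, and $\tr|\tilde x|^4\lesssim q^{k+1-2m}$ by Lemma \ref{flat}. Put $x'=Q'\tilde xQ'\in\mathcal M$. By H\"older's inequality, $\|\tilde x-x'\|\lesssim q^{-1/2}\|\tilde x\|$. So for large $\delta_0$,
\begin{equation}\label{L4}
0<\|x'\|_4\lesssim\|x'\|_2.
\end{equation}
The partial trace of $x$ over its last strand is a cap at $T$, and so $\mathcal E(x')=0$.

For an edge from $v$ to $w$ with $u_k(v)>0$, we have
$$\chi_1(v,w)=\log\frac{\delta\,d(v)}{d(w)}+\log\frac{\mult(w,f_k\otimes X_1)}{\mult(v,f_k)},$$
and both terms are non-negative. Call the edge {\it good} if $\chi_1<\log2$. At most one good edge starts at a given $v$, and at most one ends at a given $w$. Let $e\in\mathcal N'\cap\mathcal M$ be the projection onto the good edges. Then $e\mathcal Me=\mathcal Ne$, the operator $\mathcal E(e)$ is at least $\frac12$ on its support, and
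$$\tau(1-e)=\PP_{u_k}(\chi_1\geq\log2)\leq\cD_1(u_k)/\log2.$$
The first two facts give
$$\|ex'e\|_2\leq\sqrt2\,\|\mathcal E(ex'e)\|_2\leq\sqrt2\,\|x'-ex'e\|_2.$$
Hence $\|x'\|_2\lesssim\|x'-ex'e\|_2\lesssim\|x'\|_4\,\tau(1-e)^{1/4}$. By \eqref{L4}, $\cD_1(u_k)\gtrsim1$.

\smallskip\noindent{\bf Case 2: $\delta\leq\delta_0$.}
In either shading, let $z_k\in\End(X_k)$ be the projection onto the summands of depth exactly $k$. It is the largest projection annihilated by every morphism to a shorter $X_l$. So for $k\geq n$ we have $z_{k+1}\leq z_k\otimes1$ and $z_{k+1}\leq1\otimes z_{n+1}$. It follows that $\tr z_{k+1}\leq\theta\tr z_k$, where $\theta$ bounds the operator norm of the right partial trace of $z_{n+1}$ in both shadings.

That partial trace is supported under $z_n=f_n$. On a simple summand $v$ of $f_n$ it is at most $\delta-[n]/d(v)$, because $f_{n-1}\subset v\otimes X_1$. The object $f_n$ is not simple, and each of its summands has dimension at least $[n]/\delta$. So $d(v)\leq[n+1]-[n]/\delta$. Since $[n+1]=q[n]+q^{-n}$, for large $n$ we may take
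$$\theta=\max\Big(1,\ \delta-\frac1{q-1/(2\delta_0)}\Big).$$
Then $\log(q/\theta)\gtrsim1$. The vertices of depth $k$ have $\pi$-mass at most $(\tr z_k)^2$. Therefore
$$H(u_{4n})\leq2n\log q+6n\log\theta+O(\log n),$$
and $\Phi(4n)\geq6n\log(q/\theta)-O(\log n)\gtrsim n$. \qed

\subsection{End of the proof of Theorem \ref{main}}
Suppose $D\geq\delta^{3(l+m)}$, and sum Proposition \ref{transport} over $k=0,\dots,l-1$. Both sides telescope. By Lemma \ref{entropy} and the inequality $\Phi(k)\leq0$ for $k<n$, we get
$$t\,(\Phi(l)-C)\leq Cr\,(\Phi(l+m)+C)+Cl.$$
Since $t/r\gtrsim\sqrt n$, for large $n$ this gives
\begin{equation}\label{recursion}
\Phi(l+m)\geq2n^{1/3}\big(\Phi(l)-C(1+l/n)\big).
\end{equation}
Put $l_j=4n+jm$, so that $l_j\leq(4+2j)n$. By Proposition \ref{start}, \eqref{recursion} and induction on $j$,
$$\Phi(l_j)\geq c_0n^{1+j/3}\qquad\text{whenever }D\geq\delta^{3l_j}.$$
But $\Phi(l_j)\leq2l_j\log q$. So $D\geq\delta^{3l_j}$ forces $n^{j/4}\lesssim\log q$, and hence $j\lesssim\ell$. Thus $D<\delta^{3l_j}$ for some $j\lesssim\ell$, which proves (b).

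Finally, apply Corollary \ref{mixing} to the indicator functions of $*$ and of a vertex $v$. It shows that $A_k(*,v)>0$ as soon as $k$ has the parity of $v$ and $(k+1)q^{-k/3}<1/D$. So the depth is $\lesssim1+\log D/\log q\lesssim n\ell$, which proves (a). \qed

\section{Arithmetic consequences}\label{arith}

In this section $N\subset M$ has finite depth, and $\mathcal C$ is its category of $N$-$N$ bimodules. The index $\delta^2$ is a cyclotomic integer \cite[Corollary 8.53]{ENO}. It is a simple eigenvalue of $\D^2$ on the even vertices. So its Galois conjugates are eigenvalues of $\D^2$, and the dimensions of all objects of $\mathcal C$ lie in $\Q(\delta^2)$.

\subsection{Finiteness below a given index}
Fix an integer $c\geq1$. For a root of unity $\theta$, let $\langle\theta\rangle$ be the average of its conjugates over $\Q(e^{2\pi i/c})$. Write $\theta=\theta'\theta''$, where the order of $\theta'$ divides a power of $c$ and the order $k$ of $\theta''$ is prime to $c$. With $\mu$ and $\varphi$ the M\"obius and Euler functions,
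\begin{equation}\label{average}
\langle\theta\rangle=\begin{cases}\theta'\mu(k)/\varphi(k)&\text{if }\theta'^c=1,\\0&\text{otherwise.}\end{cases}
\end{equation}
In particular $\langle\theta\rangle\to0$ as the order of $\theta$ tends to infinity. The next proof uses the standard equidistribution of torsion points, as in \cite{Bi}.

\begin{lemma}\label{isolated}
Let $I_0,\varepsilon>0$. Only finitely many cyclotomic integers $\beta\in[0,I_0]$ have all their other conjugates in $[0,\beta-\varepsilon]$.
\end{lemma}
\noindent{\bf Proof.}
Suppose that $\beta_1,\beta_2,\dots$ are distinct such numbers. By Loxton's theorem \cite{L}, a cyclotomic integer whose conjugates are bounded by $I_0$ is a sum of a bounded number of roots of unity. After passing to a subsequence, $\beta_i=F(\zeta_i)$, where $\zeta_i$ is a torsion point of a fixed torus $\mathbb T^s$ and $F$ is the sum of the coordinates. We may also assume that $\zeta_i\to\zeta$, and that for each character $\omega$ of $\mathbb T^s$ either $\omega(\zeta_i)$ is eventually constant or its order tends to infinity.

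The characters of the first kind form a subgroup $\Omega$, and the quotient by $\Omega$ is torsion-free. So the annihilator $\mathbb T'$ of $\Omega$ is connected, and $\zeta_i\in\zeta\mathbb T'$ for large $i$. Choose $c$ with $\omega(\zeta)^c=1$ for all $\omega\in\Omega$. By \eqref{average}, the conjugates of $\zeta_i$ over $\Q(e^{2\pi i/c})$ become equidistributed in $\zeta\mathbb T'$. Hence $F(\zeta\mathbb T')\subset[0,F(\zeta)-\varepsilon]\cup\{F(\zeta)\}$. By connectedness $F$ is constant on $\zeta\mathbb T'$. So $\beta_i$ is eventually constant, a contradiction. \qed

\begin{lemma}\label{sieve}
If $\delta^2\in\Q(e^{2\pi i/c})$, then at most $2\delta^2$ odd primes $p<n$ satisfy $p\equiv1\pmod c$.
\end{lemma}
\noindent{\bf Proof.}
Let $\nu_k$ be the trace of the rotation on $\Hom(1,X_2^{\otimes k})=P_k$. For $k<n$, the rotation permutes the Temperley--Lieb diagrams. It fixes one of them if $k=1$, and exactly two if $k\geq2$. By \cite[Theorem 4.1]{NS},
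$$\nu_k=\sum_Zw_Z\theta_Z^k,\qquad w_Z=\frac{d(Z)\dim\Hom_{\mathcal C}(Z,X_2)}{D},$$
where $Z$ runs over the simple objects of the center of $\mathcal C$, and the twists $\theta_Z$ are roots of unity. The numbers $w_Z$ are non-negative, lie in $\Q(\delta^2)$, and have sum $d(X_2)=\delta^2$. For each prime $p$ as in the statement, averaging over the Galois group gives
$$1=\nu_p-\nu_1=\sum_Zw_Z\big(\langle\theta_Z^p\rangle-\langle\theta_Z\rangle\big).$$
Let $k$ be the prime-to-$c$ part of the order of $\theta_Z$. By \eqref{average}, the bracket vanishes unless $p\mid k$, and then its modulus is at most $2/\varphi(k/p)$. If $k$ has $j$ odd prime factors, the sum of these bounds over $p$ is at most $2j/2^{j-1}\leq2$. Summing over $p$ proves the lemma. \qed
\medskip

\noindent{\bf Proof of Theorem \ref{finite}.}
By Theorem \ref{main}, the standard invariants in question have finite depth. The other conjugates of the index lie in $[0,\lambda_*^2]$, and $\lambda_*^2\leq\delta^2-0.15$ since $q>1.3$. By Lemma \ref{isolated}, only finitely many indices occur. By Lemma \ref{sieve} and Dirichlet's theorem on primes in arithmetic progressions, $n$ is bounded. By Theorem \ref{main}(b), $D$ is bounded.

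So the multifusion category of bimodules has bounded rank and bounded fusion coefficients. A given fusion ring has finitely many categorifications \cite[Theorem 2.28]{ENO}, and each has at most one unitary structure \cite{R}. The standard invariant is determined by this unitary category together with a simple generating object. \qed

\subsection{Proof of Theorem \ref{frob}}
We may assume that $n\geq n_0$. Put $s_k=q^k-q^{-k}$, and let $e$ and $k$ denote odd integers with $3\leq e\leq n$ and $1\leq k\leq n$. Put
$$\Psi_e=\prod_{k\mid e}s_k^{\mu(e/k)},\qquad\Psi=\prod_e\Psi_e=\prod_ks_k^{M_k},\qquad M_k=\sum_{e:\,k\mid e}\mu(e/k).$$
Each $\Psi_e$ is an integer polynomial in $\delta^2$. Up to a power of the unit $q$, it is the $e$-th cyclotomic polynomial evaluated at $q^2$. Also $[k]=\prod_{e\mid k}\Psi_e$.

For odd $k\leq n$, the object $f_{k-1}$ is simple in $\mathcal C$, so $[k]$ divides $D$ by hypothesis. The indices $e$ for which a given prime ideal divides $\Psi_e$ are of the form $e_0p^j$, with $e_0$ and $p$ fixed, so they all divide the largest one. Hence $\Psi$ divides $D$. The conjugates of $d(v)$ are eigenvalues of its fusion matrix, so those of $D$ lie in $[1,D]$. By Theorem \ref{main}(b),
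\begin{equation}\label{upper}
\sum_\sigma\log|\sigma\Psi|\leq h\log D\lesssim hn\ell\log q,
\end{equation}
where $\sigma$ runs over the embeddings of $\Q(\delta^2)$.

We bound each term from below. We have $\Psi_e\gtrsim q^{\varphi(e)}$, so $\log\Psi\gtrsim n^2\log q$ for large $n$. If $\sigma\delta^2\geq4$, then $\sigma\Psi\geq1$. Indeed, as a polynomial in $\delta^2$, $\Psi$ is monic, has all its roots in $[0,4)$, and takes a positive integer value at $4$.

In the remaining case, extend $\sigma$ so that $\sigma q^2=e^{2\pi i\vartheta}$, with $\vartheta$ irrational. Then $|\sigma s_k|$ is comparable to the distance $\|k\vartheta\|$ from $k\vartheta$ to $\mathbb Z$. Among the fractions with odd denominator at most $n$, take the one nearest to $\vartheta$, and let $b$ be its reduced denominator. If $b\nmid k$, then $\|k\vartheta\|\geq1/(2n)$. If $b\mid k$, then $\|k\vartheta\|=(k/b)\|b\vartheta\|$. We have $|M_k|\leq n/k$, and $\sum_{k:\,b\mid k}M_k$ is $0$ or $1$. Therefore
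$$\log|\sigma\Psi|\geq\min(0,\log|\sigma s_b|)-O(n\log^2n).$$
The non-zero algebraic integer $q^{2b}-1$ has at most $2h$ conjugates, each of modulus at most $2q^{2n}$. Hence $\log|\sigma s_b|\geq-O(hn\log q)$.

Inserting these bounds in \eqref{upper} and dividing by $n\log q$, we obtain
$$n\lesssim h^2+h\log^2n+h\ell.$$
This implies $n\lesssim h^2+h\log\log\delta^2$. \qed

\end{document}
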